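# Tight bounds for perfect matching in regular bipartite graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goel, Kapralov and Khanna find a perfect matching in a $d$-regular bipartite graph with $n$ vertices per side in $O(n\log n)$ expected time. We determine when the logarithm is necessary. For all $d\ge(\log n)^C$, where $C$ is an absolute constant, the randomized complexity is $\Theta(n\log(2n/d))$. The algorithm extends the exposure technique of Nenadov, Steger and Su from random graphs to arbitrary regular bipartite graphs. The lower bound amplifies the trivial bound by a composition that loses only a factor $1-o(1)$ per step.

## 1. Introduction

The input is a simple $d$-regular bipartite graph with sides $A,B$ of size $n$. It is given by adjacency arrays in arbitrary order. The task is to output a perfect matching.

**Previous results.** Cole, Ost and Schirra [1] solve the problem deterministically in $O(nd)$ time. Goel, Kapralov and Khanna [4] achieve $O(n\log n)$ expected time, which is still listed as the best randomized bound in [2]. They also prove an $\Omega(nd)$ deterministic lower bound. The journal version of [4] adds a tail bound for multigraphs, excluding time $o(n\log n)$ with high probability. I know of no previous superlinear lower bound on expected time, or at constant success probability.

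For *random* graphs, Nenadov, Steger and Su [7] remove the logarithm. When $k$ vertices remain unmatched, each exposes about $\sqrt{n/k}$ neighbours. This gives the augmenting walk a much larger target, and replaces the cost $\sum_k n/k$ by $\sum_k\sqrt{n/k}=O(n)$.

**New results.**

**Theorem 1.** For all $1\le d\le n$, a Las Vegas algorithm finds a perfect matching in expected time $O(n\log(2n/d))$.

**Theorem 2.** There are constants $c,C>0$ such that the following holds for $C\le d\le n/C$. Every randomized algorithm that succeeds on each input with probability at least $1/2$ reads, on some input, at least
$$c\,n\min\{d^{\,c},\ \log(n/d)\}$$
array entries in expectation.

Since the output has size $n$, the time complexity is $\Theta(n\log(2n/d))$ once $d$ exceeds a fixed power of $\log n$. In particular:

- the algorithm of [4] is optimal for $\mathrm{polylog}\,n\le d\le n^{1-\varepsilon}$;
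- it is not optimal for $d=n^{1-o(1)}$;
- time $O(n)$ suffices for $d=\Omega(n)$.

A gap remains below polylogarithmic degree. Our constants are very large.

Theorem 1 combines the exposure technique of [7] with an index that retrieves edges across sparse cuts. Theorem 2 is a separate argument, showing that no further saving is possible. Notation is local to each of Sections 3 and 4.

## 2. The alternating walk

Let $M$ be a matching. Call unmatched vertices *free*, and write $M(v)$ for the mate of $v$. A *step* of the alternating walk goes from a left vertex to a uniformly random neighbour $b$, and then to $M(b)$. The walk stops if $b$ is free. Erasing its loops gives an alternating path.

**Lemma 3 ([4]).** In a regular bipartite multigraph with $k$ free vertices per side, the walk from a uniformly random free left vertex visits each left vertex at most $1/k$ times in expectation.

*Proof.* Let $Q$ be its substochastic transition matrix on $A$. By regularity, the indicator row vector of the free vertices is $\mathbf 1-\mathbf 1Q$. The sum $\sum_t(\mathbf 1-\mathbf 1Q)Q^t$ telescopes and is at most $\mathbf 1$. ∎

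Thus one augmentation takes at most $n/k$ steps in expectation, and a perfect matching takes at most $n(1+\ln n)$.

## 3. The algorithm

Let $K=\max\{\lceil n/d\rceil,K_0\}$, where $K_0$ is a sufficiently large integer constant. Assume $d\ge K^{400}$, since otherwise $\log n=O(\log K)$ and Lemma 3 suffices.

Give every edge weight $1/d$. Write $V=A\cup B$, let $w(S,S')$ be the weight between $S$ and $S'$, and put $\partial S=w(S,V\setminus S)$. A set $S$ spans at most $|S|^2/4$ edges, so
$$\partial S\ge |S|/2\qquad\text{if }|S|\le d.\tag{1}$$

### 3.1 Parts in which walks spread

The following partition is used only in the analysis. A related decomposition appears in [5].

**Lemma 4.** There is a partition $V_1,\dots,V_r$ of $V$, with $r\le4K$ and total weight $W\le4d/K^9$ between parts, such that:

(a) every vertex has at least $d/r$ neighbours in its own part;

(b) if a part is split into two sets of size at least $d/K^8$, the weight between them is at least $\theta=d/K^{10}$.

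*Proof.* Among partitions whose parts have size at least $d/2$, minimize $W-\theta r$. Then $r\le4K$, and comparison with the trivial partition gives $W\le\theta r$.

By (1), every part has more than $d$ vertices. Moving one vertex is therefore allowed, and minimality gives (a). Minimality also gives (b) when both sets have size at least $d/2$. Otherwise, (1) bounds the weight below by $d/(2K^8)-W\ge\theta$. ∎

A vertex *sees* a part if it has at least $d/K^2$ neighbours there. Every vertex sees its own part. Put $\ell=K^{25}$.

**Lemma 5.** Let $a\in A$ see $V_i$. Let $F$ contain all free vertices and have size at most $d/K^{60}$. Let $Z\subseteq(B\cap V_i)\setminus F$. With probability at least $|Z|/(K^{28}d)$, the walk from $a$ reaches $Z$ within $\ell+1$ steps without visiting $F$ after its start.

*Proof.* Extend $M$ arbitrarily to a bijection between the sides. This does not affect walks avoiding $F$, and makes the transition matrix $Q$ doubly stochastic. Let $\mu$ be the distribution after one step, and set
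$$\lambda=K^{-24},\qquad g=\sum_{t\ge0}(1-\lambda)^t\mu Q^t,\qquad f=\min(dg,1).$$
Then $f\ge(1-\lambda)fQ$. So $f-fQ$ has entries at least $-\lambda$ and sum zero, and
$$\sum_{u,v}Q(u,v)(f(u)-f(v))^2=2\langle f,f-fQ\rangle\le2\lambda n.$$
Put $f(b)=f(M(b))$ for $b\in B$. By Cauchy–Schwarz,
$$\frac1d\sum_{uv\text{ an edge}}|f(u)-f(v)|\le n\sqrt{2\lambda}<\theta/2.$$
We have $f=1$ on $N(a)$. Applying Lemma 4(b) to the level sets between $1/2$ and $1$ shows that fewer than $d/K^8$ vertices of $V_i$ have $f\le1/2$. Hence $g(N(b))\ge1/(4K^2)$ for every $b\in Z$.

The terms of $g$ with $t\ge\ell$ have total mass at most $K^{24}e^{-K}$. After the start, every position of the walk has point probabilities at most $1/d$. So the first $\ell$ steps meet $F$ with probability at most $2\ell|F|/d$.

The expected number of visits to $b$ in steps $2,\dots,\ell+1$, before any visit to $F$, is therefore at least
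$$\frac1d\left(\frac1{4K^2}-K^{24}e^{-K}-\frac{2\ell^2}{K^{60}}\right)\ge\frac1{8K^2d}.$$
Sum over $b\in Z$ and divide by $\ell$. ∎

### 3.2 An index for sparse cuts

Choose $\lceil10(n/d)\ln K\rceil$ independent uniformly random *roots* in $V$, and read their arrays. A vertex $v$ adjacent to a root is *covered*, and $\rho(v)$ denotes one such root. If more than $d/2$ vertices are uncovered, declare failure. Otherwise each uncovered vertex copies $\rho$ from a uniformly random covered neighbour, found by rejection sampling.

Keep one list for each ordered pair of roots, so at most $K^3$ lists. File three kinds of *items*.

1. For each vertex $v$, repeat $\lceil2000\ln K\rceil$ times: sample a neighbour $v'$ and file $v$ under $(\rho(v),\rho(v'))$.
2. Repeat $100n$ times: sample an edge $ab$, a neighbour $a'$ of $a$ and a neighbour $b'$ of $b$. File $ab$ under $(\rho(a'),\rho(b'))$.
3. File each current matching edge $ab$ under $(\rho(a),\rho(b))$.

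This takes $O(n\log K)$ expected time. Stored as arrays, the lists support updates and random access in amortized constant time.

For $I\subseteq[r]$, define
$$V_I=\bigcup_{i\in I}V_i,\qquad w_I=\partial V_I,\qquad R_I=\{v:\rho(v)\in V_I\}.$$
A list *crosses* $I$ if exactly one of its roots is in $V_I$. A vertex is *$I$-mixed* if at least $d/200$ of its edges cross the cut $R_I$.

Let $X_I$ consist of the left vertices with at most $d/100$ neighbours outside $V_I$. Let $Y_I$ consist of the right vertices with at most $d/100$ neighbours inside $V_I$. Put
$$S_I=X_I\cup(B\setminus Y_I),\qquad J_I=S_I\triangle V_I.$$
Every vertex of $J_I$ has at least $d/100$ edges across the cut $V_I$. Thus $|J_I|\le200w_I\le800d/K^9$.

**Lemma 6.** With probability at least $0.9$, the index is built and the following hold for every $I$.

(a) $|R_I\triangle V_I|\le K^3w_I$.

(b) The crossing lists contain at most $K^4w_I+K^2$ items of kinds 1 and 2.

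(c) All but at most $w_I/K^2+K^2$ of the $I$-mixed vertices occur in crossing lists.

(d) The kind-2 items in crossing lists include at least $10w(X_I,Y_I)-K^2$ disjoint edges between $X_I$ and $Y_I$.

*Proof.* The expected number of uncovered vertices is at most $2d/K^4$, so failure is declared with probability at most $4/K^4$.

Each $v$ is joined to $\rho(v)$ by its defining walk, of length at most two. In expectation, $O(\log K)\,w(V_i,V_j)$ edges between distinct parts $V_i,V_j$ meet a root. An uncovered vertex chooses any given edge with probability at most $2/d$, so each covered vertex is copied at most twice in expectation. Hence the expected number of defining walks using a $V_i$–$V_j$ edge is $O(\log K)\,w(V_i,V_j)$.

By Markov's inequality and a union bound, with probability $1-O(\log K/K)$ this number is at most $K^3w(V_i,V_j)$ for all $i\ne j$. This implies (a).

Fix such a $\rho$. Then $\partial R_I\le2K^3w_I$. The count in (b) has mean $O(K^3\log K)w_I$. There are at most $800K^3w_I$ mixed vertices, and each is missed with probability at most $K^{-10}$. Both counts are sums of independent indicators. The Chernoff bound $\Pr[Z\ge6\mathbb EZ+K^2]\le2^{-K^2}$ gives (b) and (c) for a fixed $I$.

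For (d), put $w'=w(X_I,Y_I)$ and assume $w'\ge K^2/10$. Each vertex meets weight at most $1/100+|J_I|/d\le1/90$ between $X_I$ and $Y_I$. Collect disjoint edges greedily. Until we have $10w'$ of them, weight at least $w'/2$ remains available. By (a), an available edge, when sampled, enters a crossing list with probability at least $1/2$. So each of the $100n$ trials succeeds with conditional probability at least $w'/(4n)$. By Chernoff, (d) fails with probability $e^{-\Omega(K^2)}$.

Finally take a union bound over the at most $2^{4K}$ sets $I$. ∎

Assume these properties from now on. They do not involve $M$.

### 3.3 Routes between parts

A *bridge from $i$ to $j$* is an alternating path of length one or three that begins and ends with a matching edge. It runs from a right vertex seeing $V_i$ to a left vertex seeing $V_j$. A bridge of length one is *represented* by an item equal to its edge or to either endpoint. A bridge of length three is represented by an item equal to its middle edge.

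Let $k$ be the number of free vertices per side. Write $i\to j$ if some list $\mathcal L$ represents at least $\max(k,|\mathcal L|)/K^{12}$ vertex-disjoint bridges from $i$ to $j$. A part is a *source* if at least $k/K^2$ free left vertices see it. It is a *sink* if at least $k/K^2$ free right vertices see it.

**Lemma 7.** For every $M$ with $k\ge K^{44}$, some sink is reachable from some source, possibly by a path of length zero.

*Proof.* Let $I$ be the set of parts reachable from sources, and suppose it contains no sink. Drop the subscript from $X_I,Y_I,S_I,J_I$.

A left vertex outside $X$ sees a part outside $I$. A right vertex outside $Y$ sees a part in $I$. Hence each of $X,Y$ contains at least $3k/4$ free vertices.

Let $p$ count the matching edges between $X$ and $Y$, and $q$ those between $A\setminus X$ and $B\setminus Y$. Put $w'=w(X,Y)$ and $w''=w(A\setminus X,B\setminus Y)$. Regularity and a count of vertices give
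$$w'-w''=|X|+|Y|-n\ge k/2+p-q.$$
Thus
$$\sigma:=w'+q\ge k/2+p+w''.\tag{2}$$

*The crossing lists are short.* Each vertex of $J$ has at least $d/(2r)$ neighbours in its own part outside $J$. These edges cross $S$, so $|J|\le2r\,\partial S$. Since $\partial S=w'+w''\le2\sigma$,
$$w_I\le\partial S+|J|\le18K\sigma.$$
At most $p+q+|S\triangle R_I|$ matching edges cross $R_I$. By Lemma 6(a,b), the crossing lists therefore contain at most $K^6\sigma$ items in total.

*They represent at least $\sigma/4$ disjoint bridges leaving $I$.* Suppose first that $q\ge\sigma/2$. Each edge counted by $q$ is a bridge leaving $I$. If it does not cross $R_I$, one of its endpoints is mixed, by Lemma 6(a). By Lemma 6(c), at most $18\sigma/K+K^2\le\sigma/4$ of these bridges are unrepresented in crossing lists.

Otherwise $w'\ge\sigma/2$. Take the edges from Lemma 6(d). Discard those meeting a free vertex or an edge counted by $p$. By (2), we discard at most $2k+2p\le4\sigma$, leaving at least $\sigma-K^2$. Each remaining edge $ab$ has $M(a)\notin Y$ and $M(b)\notin X$. So the paths $M(a),a,b,M(b)$ are disjoint bridges leaving $I$.

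There are at most $K^3$ lists and $16K^2$ pairs of parts. Hence one crossing list $\mathcal L$ represents at least $\sigma/K^6\ge\max(k,|\mathcal L|)/K^{12}$ disjoint bridges from one $i\in I$ to one $j\notin I$. This is a contradiction. ∎

### 3.4 Exposure rounds

Let $s=\lceil K^{22}\sqrt{n/k}\rceil$. A *round* has three steps. The second is the exposure step of [7].

1. From each list $\mathcal L$, choose a uniformly random set of $\min(k,|\mathcal L|)$ items. Their vertices, the mates of those vertices, and all free vertices are the *terminals*.
2. Each right terminal samples $s$ neighbours. Each left terminal starts $s$ independent alternating walks of at most $\ell+1$ steps.
3. Form the graph consisting of the terminals, the chosen and sampled edges, and the matching edges meeting them. Run Hopcroft–Karp on it, starting from $M$, until no augmenting path has at most $K^{27}$ vertices.

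A Hopcroft–Karp phase takes linear time, augments along shortest augmenting paths, and increases their minimum length [6]. There are at most $K^4k$ terminals. So a round takes time $O(K^4ks\ell K^{27})=O(K^{78}\sqrt{nk})$.

**Lemma 8.** Suppose $K^{44}\le k\le k_0:=\lfloor d/K^{300}\rfloor$, and at most $d/K^3$ matching edges join different parts. With probability at least $1/2$, a round enlarges $M$ by at least $k/K^{71}$.

*Proof.* Fix a simple route $i_0\to\dots\to i_u$ from Lemma 7, and put $k'=\lceil k/(2K^{12})\rceil$. By the hypergeometric Chernoff bound, with probability at least $0.9$ the chosen items represent $k'$ disjoint bridges for every arc of the route.

For $j<u$, let $T_j$ be the right ends of these bridges from $i_j$ to $i_{j+1}$. Let $T_u$ consist of $k'$ free right vertices seeing $V_{i_u}$.

Reveal in turn the neighbours sampled by $T_j$. A neighbour $a$ sampled by $b$ creates the *$j$-mark* $M(a)$, with *owner* $b$, if $a$ is not a terminal, $M(a)\in V_{i_j}$, and $M(a)$ is not already a $j$-mark. Each sample creates a mark with conditional probability at least
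$$K^{-2}-K^{-3}-(K^4k+k's)/d\ge1/(2K^2).$$
So with probability at least $0.9$, every $j$ has at least $k's/(4K^2)$ marks.

We now make $\lfloor k/K^{43}\rfloor$ attempts to exhibit disjoint augmenting paths. Each uses at most $r(2\ell+8)\le K^{27}$ vertices. Thus the set $U$ of vertices used so far has size at most $k/K^{16}$.

An attempt starts at an unused free left vertex seeing $V_{i_0}$. At stage $j$ it is at a left terminal seeing $V_{i_j}$. Call a $j$-mark *usable* if it avoids $U$, and so does its owner's bridge (its owner, if $j=u$). At most $(s+1)|U|$ marks are unusable, so at least $k's/(8K^2)$ remain.

The current terminal's walks have not yet been examined. Apply Lemma 5 to them, with $F$ consisting of $U$ and the terminals. The probability that none reaches a usable mark in the required way is at most
$$\exp\left(-\frac{ks^2}{K^{43}n}\right)\le e^{-K}.$$
On success, follow the loop-erased walk to the first usable mark, then go to its mate and to its owner. Continue through the owner's bridge, or finish if $j=u$.

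An attempt fails with probability at most $4Ke^{-K}$. So with overall probability at least $1/2$, the graph in step 3 contains $k/K^{44}$ disjoint augmenting paths with at most $K^{27}$ vertices each. Every one must meet a path used in step 3, and each path used there meets at most $K^{27}$ of them. ∎

**Proof of Theorem 1.** Use Lemma 3 until $k=k_0$, at expected cost $O(n\log K)$. By the same lemma, the expected number of matching edges between parts is then $O(W\log K)$. It is at most $d/K^4$ with probability at least $0.9$.

Build the index and run rounds until $k<K^{44}$. The rounds insert at most $k_0K^{27}\le d/K^4$ matching edges, so the hypothesis of Lemma 8 persists. Halving $k$ takes $O(K^{71})$ rounds in expectation. The costs form a geometric series with sum $O(K^{149}\sqrt{nk_0})=O(n)$.

Finish using Lemma 3, at expected cost $O(n\log K)$. With a sufficiently large cutoff of order $n\log K$, the whole procedure succeeds with probability at least $1/2$. Restart on failure. ∎

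## 4. The lower bound

### 4.1 Reduction to an amplification statement

Describe a $d$-regular bipartite multigraph by giving each vertex $d$ *slots*, with a bijection between left and right slots. A query to a slot returns its mate.

A distribution on such multigraphs, with $N$ vertices per side, is *$f$-hard* if every algorithm needs at least $fN$ queries in expectation before the queried edges contain a perfect matching. Every distribution is $1$-hard, and Lemma 3 gives $f\le1+\ln N$. A disjoint union of independent $f$-hard instances is $f$-hard, since an algorithm for one instance can simulate the others.

**Proposition 9.** There are constants $x_0,C$ with the following property. Let $x\ge x_0$, and let $h\ge x$ be an integer. Suppose there is an $f$-hard distribution with at most $2^x$ edges, where $f\ge1$. Then, for every $d\ge(2^xh)^C$, there is a $(1-C/x)hf$-hard distribution of degree $d$ with at most $(2^xh^C)^{h+1}$ vertices per side.

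**Proof of Theorem 2 from Proposition 9.** Let $\varphi(x)\ge1$ be the supremum of the hardness attainable with at most $2^x$ edges. For large $y$, apply the proposition with
$$x=y^{1/3},\qquad h=\left\lfloor\frac{y}{x+(C+1)\log_2y}\right\rfloor$$
and the least permitted degree. The result has at most $2^y$ edges, so
$$\frac{\varphi(y)}y\ge\left(1-O\Big(\frac{\log y}{y^{1/3}}\Big)\right)\frac{\varphi(y^{1/3})}{y^{1/3}}.$$
The errors are summable under iteration. Hence $\varphi(y)=\Omega(y)$.

Given $n,d$, take the largest integer $h$ with $h^{2C}\le d$ and $h^{(C+1)(h+1)}\le n/(4d)$. Apply the proposition with $x=\log_2h$, and take disjoint copies. We obtain an $f$-hard distribution of degree $d$ with
$$\frac n{8d}\le N\le\frac n{4d},\qquad f=\Omega(h\log h)=\Omega\big(\min\{d^{1/(2C)},\log(n/d)\}\big).$$
Taking the constant in Theorem 2 large ensures $x\ge x_0$ and $f\ge4$.

Now use Tutte's gadget [8]. Replace each vertex by $K_{d,d-1}$, whose larger side represents its slots, and join mated slots. Pad to $n$ vertices per side with a fixed simple $d$-regular bipartite graph. The result is simple and $d$-regular. A perfect matching uses exactly one external edge per gadget, and so gives a perfect matching of the multigraph.

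Order all arrays independently and uniformly. Simulate an algorithm that reads at most $q$ entries in expectation, querying a slot only when its external entry is read. Each of the first $\lfloor d/2\rfloor$ distinct entries read in an array is external with conditional probability at most $2/d$. In expectation, at most $2q/d$ arrays are read further. So we make at most $4q/d$ queries in expectation.

Verify the output with at most $N$ more queries, and repeat on failure. Then $2(4q/d+N)\ge fN$, so $q=\Omega(fn)$. ∎

It remains to prove Proposition 9. We replace each edge of the given instance by many long chains of smaller instances, and repeat this on $h$ levels. Chains of weakly joined blocks were used against uniform sampling in [3]. Here, learning an edge essentially requires traversing a chain. That work is concentrated in very few of the smaller instances, so the costs of the levels add.

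Let the given distribution have $k$ vertices per side and degree $d_0$. Put
$$L=h^8,\quad T=h^{30},\quad P=kd_0T,\quad m=PL,\quad D=\lceil(me^x)^{100}\rceil,\quad \Delta_0=d_0TmD.$$
For large $C$ we have $d\ge2\Delta_0^2$. Write $d=R\Delta_0+r$ with $\Delta_0\le r<2\Delta_0$, and put $\Delta=d/R$. Then $R\ge\Delta_0$ and $\Delta_0\le\Delta\le m^2D$. Finally let $\xi=\exp(-D^{1/3})$.

### 4.2 Port systems

This gadget hides the points where a chain enters and leaves a smaller instance, while keeping degrees exact.

A *port system* lives on a complete $m$-ary tree of height $i<h$. Each leaf has a left vertex with $D$ *out-stubs* and a right vertex with $D$ *in-stubs*. All are *open* at that leaf.

At an internal node, the stubs open at its children *arrive*, $mD$ in each direction. Choose a uniformly random matching of size $(m-1)D$ between the arriving out-stubs and in-stubs. The other $D$ stubs in each direction are open at this node. We define these matchings on the ranks of the arriving stubs in left-to-right order, so they are independent.

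A *sample* at a vertex picks each of its stubs with probability $1/\Delta$, and otherwise picks nothing in this system. It reveals the picked stub's partner, if there is one.

A leaf *dies* once it has received at least $x\Delta$ samples. An internal node dies once at least a $1-1/h$ fraction of its leaves lie in subtrees of dead descendants. A node is *live* if neither it nor an ancestor in the system is dead. By induction on height, after $Q$ samples the number of non-live leaves is at most
$$(1-1/h)^{-i}\frac Q{x\Delta}\le\frac{eQ}{x\Delta}.\tag{3}$$

The *targets* are the out-stubs open at the root. A *hit* occurs when a target is sampled or its leaf ceases to be live.

**Lemma 10.** Suppose a strategy knows the in-stubs open at the root, samples adaptively, and stops no later than the first hit. Let $Q$ count its samples and $Q_{\rm left}$ its left samples. Let $\sigma$ be a stopping time, and $\mathcal E$ the event that it is reached. Then
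$$\Pr[\text{a hit occurs after }\sigma]\le\frac D{\Delta m^i}\,\mathbb E\big[(Q_{\rm left}+5Q/x)\mathbf 1_{\mathcal E}\big]+\xi.$$
The symmetric statement holds for in-stubs and right samples.

*Proof.* We reveal the system lazily. A stub is *revealed* once we know its partner and the node where they are matched, or know that it is open at the root.

For either direction, let $U_v$ count the unrevealed stubs open at $v$. At an internal node $z$, let $S_z$ count the unrevealed arriving stubs. The number $E_z=S_z-U_z$ of unrevealed matching edges at $z$ is the same for both directions. Given the history, the remaining matchings are uniform with these counts.

A newly sampled stub therefore *ascends*. At $z$, it stays open with probability $U_z/S_z$ and is matched otherwise. Its partner then *descends*: at each node $z'$ it belongs to the child $u$ with probability $U_u/S_{z'}$, using the counts for its own direction.

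Initially, reveal the root's open in-stubs by descents. After a sample causes deaths, update all statuses and reveal the matchings inside the highest newly dead subtree. Then let the remaining open stubs of that subtree ascend one at a time.

Each decrement multiplies a count $Z$ by $1-1/Z$. Separate these factors according to their cause:
$$U_v=Da_vb_v,\qquad S_z=mDA_zB_z,\qquad E_z=(m-1)D\gamma_z^{\rm out}\gamma_z^{\rm in}.$$
Here $a,A$ collect the factors from ascents and $b,B$ those from descents. Each $\gamma$ collects the factors from ascents in its direction.

Put $\eta=D^{-0.1}$. We claim that, except with probability $\xi$, all the following ratios stay in $[e^{-\eta},e^\eta]$ at live nodes until the first hit:
$$\frac{a_z}{A_z},\qquad\frac{\gamma_z}{A_z},\qquad\frac{b_u}{B_{\operatorname{parent}(u)}},\qquad\frac{a_v}{(1-1/\Delta)^{t_v}}\quad(v\text{ a leaf}).\tag{4}$$
Here $t_v$ counts the samples at the relevant vertex of $v$. We omit the root's in-direction count $U$ and its ratio $a/A$ throughout.

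First stop the process if a count at a live node falls below $D^{0.9}$. Each ratio in (4) changes during at most $D^{1.1}$ draws. In a draw, a class of size $U$ is selected with probability $U/S$, and the logarithm of the ratio changes by
$$\mathbf 1_{\rm selected}\ln(1-1/U)-\ln(1-1/S).$$
This increment has absolute value at most $2D^{-0.9}$ and conditional mean $O(D^{-1.8})$. The maximal Azuma inequality bounds the failure probability for one ratio by $e^{-\Omega(D^{1/2})}$. There are $O(m^h)$ ratios, so the total is at most $\xi$.

Next we show that (4) prevents this stop. A live leaf has $a_v\ge e^{-2x}$. Since $S_z=\sum_uU_u$ over the children $u$ of $z$,
$$A_z\ge\frac{e^{-\eta}}m\sum_{u\text{ a live child}}a_u.$$
More than a $1/h$ fraction of a live node's leaves are live. Induction on height therefore gives $a_z,A_z,\gamma_z\ge\mu:=e^{-2x}/(2h)$. Consequently, at a live node $z$ and its live children $u$,
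$$S_z\ge E_z\ge(m-1)D\mu^2,\qquad B_z\ge\mu^2/2,\qquad U_u\ge D\mu^3/4.$$
All these counts exceed $2D^{0.9}$. The root's out-count equals $D$ until the first hit. One ascent and its descent decrease each count by at most one, so the stop never occurs. This proves the claim.

While (4) holds, the conditional expected number of targets at a live leaf $v$ is
$$U_v\prod_{z\text{ above }v}\frac{U_z}{S_z}
=\frac D{m^i}\,a_vb_v\prod_z\frac{a_zb_z}{A_zB_z}
\le\frac D{m^i}e^{2h\eta}\le(1+1/x)\frac D{m^i}.$$
A left sample therefore picks a target with conditional probability at most $(1+1/x)D/(\Delta m^i)$. A death causes a hit with conditional probability at most $(1+1/x)D/m^i$ times the number of leaves ceasing to be live. Sum over the steps after $\sigma$ and apply (3). ∎

### 4.3 The construction

Take a complete $m$-ary tree of height $h+1$. Each leaf is an *atom*, consisting of a left and a right vertex. Write $|v|$ for the number of atoms below $v$, and $N_0=m^{h+1}$.

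**Ports.** Every node of height $0,\dots,h-1$ is the root of an independent port system on its subtree, with its own stubs. A node $X$ of height $1,\dots,h$ is a *trap*. Consider the $m$ systems rooted at its children. The $mD$ out-stubs open at their roots are the *exits* of $X$. The corresponding in-stubs are its *entrances*.

**Chains.** A node $Y$ of height $2,\dots,h+1$ is a *site*. Give it $k$ new left vertices, $k$ new right vertices, and an independent hidden instance $H_Y$ on them from the given distribution. The edges of $H_Y$ are not inserted.

Divide the $m$ children of $Y$ into $L$ fixed layers of size $P$. Divide layer $1$ into fixed groups of size $T$, one for each left slot of $H_Y$. Do the same in layer $L$ for the right slots. Label each layer bijectively by $[P]$, uniformly subject to the condition that groups of mated slots receive the same set of labels.

The traps $X_1,\dots,X_L$ with a common label form a *chain*, corresponding to an edge $ab$ of $H_Y$. Join $a$ to all entrances of $X_1$, and all exits of $X_L$ to $b$. Match the exits of $X_j$ to the entrances of $X_{j+1}$ in order. These $mD$ edges form a *link*.

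**Multiplicities.** Give every edge defined so far multiplicity $R$. Inside each atom add an edge of multiplicity $d-hDR$.

Each site vertex still lacks degree $r$. Join the $j$th left and right vertices of $Y$ by a *wire*. This is a path with $|Y|/m$ new vertices per side, whose multiplicities alternate $r,d-r,\dots,r$.

The result is $d$-regular, and all multiplicities are at least $\Delta_0$. Its number of vertices per side satisfies
$$N\le N_0(1+2kh/m)\le(1+1/x)N_0,\tag{5}$$
which gives the size bound in Proposition 9.

We first work in a *sampling model*. A sample at a vertex returns an incident edge with probability equal to its multiplicity divided by $d$. Each stub thus has probability $1/\Delta$, as in Lemma 10.

Fix an algorithm that stops only when its sampled edges contain a perfect matching. Let $Q$ count its samples, and $Q_v$ those made at atoms below $v$. We prove
$$\mathbb EQ\ge(1-O(1/x))hfN_0.\tag{6}$$
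Since $f\le1+\ln k\le h$, we may assume $\mathbb EQ\le h^2N_0$.

### 4.4 Links are expensive, and most sites stay isolated

A link is *found* when one of its stubs is first hit in that stub's port system. It is found *by* the trap containing that stub. A trap is *active* once one of its links has been found. A link is *paid* if the trap finding it was already active before the current sample.

Apply Lemma 10 to each system rooted at a child of a trap $X$, in each direction that leads to a link. Condition on all randomness outside that system, and stop when the link is found from either side. Until then, the run is a strategy of the kind allowed in the lemma. Take $\sigma$ to be either zero or the time at which $X$ becomes active.

Since $mD/\Delta\le1/(d_0T)$, summing over systems and directions gives
$$\mathbb E[\text{links found by }X]\le\frac{2\,\mathbb EQ_X}{d_0T|X|}+2m\xi,\tag{7}$$
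$$\mathbb E[\text{paid links found by }X]\le\frac{(1+10/x)\,\mathbb E[Q_X\mathbf 1_{X\text{ active}}]}{d_0T|X|}+2m\xi.\tag{8}$$
Both bounds also hold for a run truncated at a stopping time determined by the samples and found links. If $Y$ is the parent of $X$, then $1/(d_0T|X|)=kL/|Y|$.

A node $z$ is *breached* if a sample at an atom below $z$ picks a stub that arrives at $z$, in a system rooted at or above $z$. At the end of the run, call a node *bad* if it is

- a trap in layer $1$ or $L$;
- an active trap;
- breached; or
- a site with a wire whose edges of multiplicity $r$ have all been sampled.

A site is *clean* if neither it nor any ancestor is bad.

We use the following observation. Suppose a stub arrives at $z$ and its edge is sampled from the other end. If the edge was matched at $z$, that sample breaches $z$. Otherwise a proper ancestor of $z$ is bad: either the node where the edge was matched, or the trap of which the stub is an entrance or exit.

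**Lemma 11.** The expected number of atoms below bad nodes is at most $3N_0/h^7$.

*Proof.* End layers contribute at most $2hN_0/L$. By (7), active traps contribute at most $4h\,\mathbb EQ/T+4hm\xi N_0$.

Suppose $z$ is breached and has no bad proper ancestor. By the observation, the first sampled edge with a stub arriving at $z$ was sampled at such a stub. Apply Lemma 10 to the subsystem below each child of $z$, for each direction and each of the at most $h$ systems. Stop when an edge containing a target is sampled from either end, or at an earlier hit. The event in question has probability at most
$$\frac{2h\,\mathbb EQ_z}{T|z|}+2hm\xi.$$
These nodes therefore contribute at most $2h^2\mathbb EQ/T+2h^2m\xi N_0$.

Finally, a sample returns a wire edge of multiplicity $r$ with probability at most $r/d\le2/(mT)$. Making $Y$ bad in this way requires at least $|Y|/m$ such edges. The contribution is at most $2\mathbb EQ/T$.

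Substitute $\mathbb EQ\le h^2N_0$ and the values of $L$ and $T$. ∎

**Lemma 12.** If $Y$ is clean, the edges of $H_Y$ having a chain with all links found contain a perfect matching of $H_Y$.

*Proof.* Fix a perfect matching among the sampled edges. The *body* of a child $X$ consists of its atoms, together with the vertices and wires of all sites in its subtree. It has equally many left and right vertices.

An edge leaving this body is an entrance or exit edge of $X$, an entrance or exit edge of $Y$, or has a stub arriving at $Y$. By cleanliness and the observation, no edge of the last two kinds was sampled. So the matching uses equally many entrances and exits of $X$.

No vertex of $H_Y$ is matched into its wire, since that would force all the wire's edges of multiplicity $r$ into the matching. Each is therefore matched into a chain, and the matching uses an edge of every link of that chain. These chains give the required perfect matching. ∎

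### 4.5 Simulating one site

Fix a site $Y$, and put $\tau=h^5$ and $\nu=\tau kL$. Truncate the run once $Q_Y$ reaches $\tau|Y|$ or at least $\nu$ links between children of $Y$ have been found.

**Lemma 13.** The truncated run can be simulated with slot queries to $H_Y$, so that every chain with all links found has its edge queried. The expected number of queries is at most
$$\frac{\mathbb E[\text{paid links between children of }Y]}{L-3}+O(k/h^2).$$

*Proof.* The simulator generates everything except $H_Y$ and the labels of the children of $Y$. It reveals a trap's label when the trap becomes active. This needs $O(\nu)$ operations of two kinds: find the label of a given trap, or find the trap with a given label in a given layer. In an interior layer, either operation is a uniform choice among unused values.

Call a slot *resolved* once it or its mate has been queried. Resolve a slot whenever its group has $\sqrt T$ labelled traps. This costs $O(\nu/\sqrt T)$ queries.

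Consider an unlabelled trap $X$ in an end layer. Given $H_Y$ and the revealed labels, the probability that its label is already revealed in the other end layer is
$$q(X)=\frac{\#\{\text{labels revealed in the mate group but not in }X\text{'s group}\}}{\#\{\text{unlabelled traps in }X\text{'s group}\}}.$$
We can toss a coin with this probability cheaply. If the slot is resolved, $q(X)$ is known. Otherwise $q(X)\le2/\sqrt T$. In that case, with probability $2/\sqrt T$ resolve the slot and report heads with probability $q(X)\sqrt T/2$. In all other outcomes report tails.

The following rules reproduce the exact conditional distributions in an end layer.

- **Label of $X$.** Toss its coin. On heads, choose uniformly among the labels counted in the numerator. On tails, choose uniformly among labels revealed in neither end layer.
- **Trap for a label revealed in neither end layer.** Draw uniformly random unlabelled traps until one gives tails. This takes at most two draws in expectation, since $\nu$ is much smaller than $P$.
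- **Trap for a label revealed in the other end layer.** Resolve its slot there, and choose a uniformly random unlabelled trap in the mate group.

The coins cost $O(\nu/\sqrt T)$ queries in expectation. Whenever both ends of a chain are labelled, its edge has been queried.

It remains to count the queries made by the third rule, at most one per chain. Call a sample a *start* if it causes an inactive child of $Y$ to find a link. A start finds at most two links.

If a chain has had only one start, its found links are consecutive. When both its ends are labelled, all $L-1$ links are found, and at least $L-3$ are paid.

A second start in a chain must receive an already revealed label. If it does so through heads, the edge is already resolved. Otherwise it is a uniform choice among $P-O(\nu)$ labels, of which $O(\nu)$ have been revealed. The expected number of such starts is $O(\nu^2/P)$.

Finally, $\nu/\sqrt T+\nu^2/P=O(k/h^2)$. ∎

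### 4.6 Adding the levels

Let $\phi_Y$ be the probability that $Y$ is not clean or its run is truncated. By Markov's inequality and (7), truncation has probability at most $3\mathbb EQ_Y/(\tau|Y|)+2m^2\xi$. There are $h$ levels of sites, so Lemma 11 gives
$$\sum_Y|Y|\phi_Y=O(N_0/h^2).\tag{9}$$

After the simulation, if the queried edges contain no perfect matching of $H_Y$, finish using Lemma 3. This costs at most $hk$ further queries in expectation. By Lemmas 12 and 13, it is needed with probability at most $\phi_Y$.

Let $Q'_Y$ count the samples of the truncated run made at atoms of those children of $Y$ that are active at its end. The hardness of $H_Y$, Lemma 13 and (8) give
$$fk\le(1+O(1/x))\frac k{|Y|}\mathbb EQ'_Y+O(k/h^2)+hk\phi_Y.\tag{10}$$

**Each sample is counted in $Q'_Y$ for at most one clean site $Y$.** Indeed, such a sample lies in an active child of $Y$, and no site at or below that child is clean. For the other sites use $Q'_Y\le\tau|Y|$. Lemma 11 yields
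$$\sum_Y\mathbb EQ'_Y\le\mathbb EQ+3\tau hN_0/h^7=\mathbb EQ+O(N_0/h).$$
Multiply (10) by $|Y|/k$ and sum over sites. Using (9) and $\sum_Y|Y|=hN_0$, we obtain
$$hfN_0\le(1+O(1/x))\mathbb EQ+O(N_0/h).$$
This proves (6).

**Returning to slots.** Expand each edge into as many parallel copies as its multiplicity. At each vertex, assign the copies to slots independently and uniformly. We simulate slot queries by samples. Call a copy, and its two slots, *used* once it has been returned.

A query to an unused slot of $v$ must return a uniformly random unused copy at $v$. Sample an edge at $v$, and accept it with probability equal to the fraction of its copies that are unused. Repeat until acceptance. Its other slot is uniform among the unused slots of its other endpoint. While at most $d/x$ slots of $v$ are used, this takes at most $1/(1-1/x)$ samples in expectation.

Once more than $d/x$ slots of $v$ are used, sample until the multiplicities of the edges seen at $v$ sum to $d$. No further samples at $v$ are then needed. There are at most $\Delta_0+1$ edges at $v$, each of multiplicity at least $\Delta_0$. So this costs $O(d\log\Delta_0/\Delta_0)\le d/x^2$ samples in expectation. After $q$ slot queries, it has happened at no more than $2qx/d$ vertices.

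Thus any slot algorithm gives a sampling algorithm whose expected cost is larger by a factor of at most $1+O(1/x)$, and every edge it returns has been sampled. By (5) and (6), our distribution is $(1-O(1/x))hf$-hard. This proves Proposition 9 and completes the proof of Theorem 2. ∎
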